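\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sub}{sub}
\DeclareMathOperator{\tr}{tr}

\title[Bohr--Sommerfeld conditions without symmetry]{Bohr--Sommerfeld conditions for quasi-normal modes of perturbed Kerr--de Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Bohr--Sommerfeld condition for quasi-normal modes of small smooth stationary perturbations of any rotating subextremal Kerr--de Sitter black hole, with no assumption of spatial symmetry or integrability. It describes, to any prescribed polynomial accuracy, all high frequency modes whose decay rates lie in a set of nearly full measure. For axisymmetric perturbations there is no exceptional set and the error is $O(|\omega|^{-\infty})$. An example shows that this last statement is false without symmetry.
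\end{abstract}

\maketitle

Quasi-normal modes (QNMs) are the complex frequencies at which a black hole rings down. Those with large real part and bounded imaginary part are produced by trapped light rays. For Schwarzschild--de Sitter black holes they approach a lattice~\cite{SZ}. For slowly rotating Kerr--de Sitter black holes, Dyatlov~\cite[Theorem~1]{Dy12} proved that in each strip they are given, modulo $O(|\omega|^{-\infty})$, by the values of a symbol $\mathcal F(m,l,k)$ at integer points. His proof separates variables. He asked what remains for rapid rotation and for perturbed metrics, and noted that a generic perturbation destroys the integrability behind such a formula.

In this paper we show that the formula survives for most decay rates. The perturbation need not have any spatial symmetry, and the rotation speed can take any nonzero subextremal value.

The Fredholm theory of QNMs is due to Vasy~\cite{Va}. Petersen and Vasy~\cite{PV1,PV2} extended it to the full subextremal range, where they also proved that the trapping is normally hyperbolic. For stationary perturbations, Dyatlov~\cite{Dy15a,Dy15b,Dy16} obtained gaps between bands of QNMs and a Weyl law in the first band, under pinching conditions. These results locate and count the modes but do not describe them individually. In spherical symmetry, Hitrik and Zworski~\cite{HZ} extended the quantization condition to a sector; see also Stucker~\cite{St}. In the physics literature, the relation between QNMs and general trapped orbits is studied in~\cite{Yang} for Kerr and in~\cite{CCT} for some deformed metrics.

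Let $g^\circ$ be a subextremal Kerr--de Sitter metric with rotation parameter $a$. We consider it on $\mathbb R_t\times X$, where $X$ is a compact slice reaching past both horizons and $\partial_t$ is a Killing field for which the trapped light rays have positive energy. (Such fields always exist, and for small $a$ the usual one qualifies; see Section~\ref{s:metric}.) A metric $g$ is \emph{stationary} if it is invariant under $\partial_t$. Its QNMs are the $\omega$ for which $\Box_g(e^{-i\omega t}u)=0$ has a nonzero solution $u\in C^\infty(X)$. We compare them with \emph{pseudopoles}
\begin{equation}\label{e:F}
\mathcal F(m,l,k)\sim\sum_{j\geq0}\ell^{1-j}f_{m,j}(k/\ell),\qquad \ell=l+\tfrac12,\quad 0\leq m<M,\quad |k|\leq l,
\end{equation}
where $m,l,k$ are integers and
$$
f_{m,0}=f,\qquad f_{m,1}=-i(m+\tfrac12)\beta
$$
for two positive functions $f,\beta$ on $[-1,1]$. We say that QNMs and pseudopoles \emph{agree modulo $O(|\omega|^{-N})$ in a region} if a part of the former is in bijection with a part of the latter, counting multiplicities, so that each part contains all the points in the region and matched points differ by $O(|\omega|^{-N})$.

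\begin{theo}\label{t:kam}
Assume that $a\neq0$, and fix $\nu_0,\delta_0>0$ and $N\in\mathbb N$. There exist $M,n\in\mathbb N$ and $\varepsilon>0$ such that the following holds for each smooth stationary metric $g$ with $\|g-g^\circ\|_{C^n}<\varepsilon$. There are a compact set $\mathscr G\subset[0,\nu_0]$ of measure at least $\nu_0-\delta_0$, functions $f_{m,j}\in C^N([-1,1])$, $j\leq N$, and a constant $C_\omega$ such that the QNMs of $g$ and the pseudopoles~\eqref{e:F} agree modulo $O(|\omega|^{-N})$ in the region
\begin{equation}\label{e:region}
\Real\omega>C_\omega,\qquad \dist(-\Imag\omega,\mathscr G)\leq|\omega|^{-1/4}.
\end{equation}
Outside the $O(|\omega|^{-N})$ neighborhoods of the pseudopoles, the resolvent is polynomially bounded in this region. The functions $f,\beta$ are $\delta_0$-close in $C^1$ to the functions $f^\circ,\beta^\circ$ belonging to $g^\circ$.
\end{theo}

The modes in Theorem~\ref{t:kam} are carried by KAM tori in the trapped set. On the torus with actions $(\ell,k)$, the energy is $\ell f(k/\ell)$ and the transversal Lyapunov exponent is $\beta(k/\ell)$.

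These modes are numerous. The function $\beta^\circ$ is analytic and nonconstant (Proposition~\ref{l:twist}), so the set where $(m+\frac12)\beta\in[0,\nu_0]\setminus\mathscr G$ has small measure when $\delta_0$ is small. Count the lattice points with $\Real\mathcal F\leq R$ and let $R\to\infty$. The number of modes described is then at least a fraction $1-o(1)$, as $\delta_0\to0$, of the number $cR^2$ of QNMs of $g^\circ$ in the same strip.

The exceptional set disappears if the perturbation keeps the axial symmetry. The next theorem allows $a=0$, and for $g=g^\circ$ it removes the assumption of slow rotation from~\cite[Theorem~1]{Dy12}.

\begin{theo}\label{t:sym}
There exists $\varepsilon>0$ such that for each smooth stationary axisymmetric metric $g$ with $\|g-g^\circ\|_{C^3}<\varepsilon$ there are $f_{m,j}\in C^\infty([-1,1])$ with the following property. For each $\nu_0$ there exist $M,C_\omega$ such that the QNMs of $g$ and the pseudopoles~\eqref{e:F} agree modulo $O(|\omega|^{-\infty})$ in the region
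\begin{equation}\label{e:strip}
\Real\omega>C_\omega,\qquad\Imag\omega>-\nu_0.
\end{equation}
The QNM matched with $(m,l,k)$ is a simple pole of the resolvent on functions of angular momentum $k$.
\end{theo}

One would like to have the conclusion of Theorem~\ref{t:sym} under the hypotheses of Theorem~\ref{t:kam} for all $a$. This is false.

\begin{theo}\label{t:no}
Let $a=0$. There are static metrics $g$, arbitrarily close to $g^\circ$ in $C^\infty$, and $\nu_0>0$ with the following property. For no $M$ and no $f_{m,j}\in C^2([-1,1])$ with $f_{m,0}>0$ do the QNMs of $g$ agree modulo $o(1)$ with the numbers~\eqref{e:F} in a region~\eqref{e:strip}.
\end{theo}

The proofs replace separation of variables by a microlocal reduction to pseudodifferential operators $Q_m$ on the sphere, one for each $m$ (Section~\ref{s:radial}). It rests on the ladder of operators introduced in~\cite{Dy16}. We restrict each rung of this ladder to the trapped set and use the restrictions to pose a Grushin problem. Related models for bands of resonances appear in~\cite{GS,FT,Dy15a}.

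The operators $Q_m$ are studied in Section~\ref{s:angular}, by the averaging method of~\cite{We,CdV} and the KAM theorem. They are not selfadjoint, so quasimodes on KAM tori, as in~\cite{La}, do not by themselves produce eigenvalues. We instead use the variation of the decay rate from torus to torus to invert $Q_m-\omega$ away from finitely many tori. This idea comes from Hitrik, Sj\"ostrand and V\~u Ng\d{o}c~\cite{HSV}, who work with analytic operators. Theorem~\ref{t:no} is proved in Appendix~\ref{s:example}.

Two questions remain open. The size of the perturbation in Theorem~\ref{t:kam} depends on $N$, because the perturbed trapped set has only finite regularity; we do not know whether this dependence is necessary. We also prove nothing about modes whose decay rates stay away from $\mathscr G$. In particular, we have no analogue of Theorem~\ref{t:no} for $a\neq0$.

\section{Proofs of Theorems~\ref{t:kam} and~\ref{t:sym}}

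\subsection{Kerr--de Sitter metric and its perturbations}\label{s:metric}

Let $M_0>0$ be the mass and $\Lambda>0$ the cosmological constant. Put
$$
\Delta_r=(r^2+a^2)\Big(1-\frac{\Lambda r^2}3\Big)-2M_0r,\qquad \alpha=\frac{\Lambda a^2}3,\qquad \Delta_\theta=1+\alpha\cos^2\theta .
$$
In Boyer--Lindquist coordinates, the dual metric $G^\circ$ takes on the covector $-E\,dt+\xi_r\,dr+\xi_\theta\,d\theta+k\,d\varphi$ the value given by
\begin{equation}\label{e:metric}
\begin{gathered}
(r^2+a^2\cos^2\theta)\,G^\circ=\Delta_r\xi_r^2-\frac{(1+\alpha)^2W^2}{\Delta_r}+\lambda,\\
W=(r^2+a^2)E-ak,\qquad
\lambda=\Delta_\theta\xi_\theta^2+\frac{(1+\alpha)^2(aE\sin^2\theta-k)^2}{\Delta_\theta\sin^2\theta}.
\end{gathered}
\end{equation}
Subextremality means that $\Delta_r$ has four distinct real roots. The horizons lie at the two largest ones, $0<r_-<r_+$.

After suitable functions of $r$ are added to $t$ and $\varphi$, the metric extends to $\mathbb R\times X$, where $X=[r_--\delta,r_++\delta]\times\mathbb S^2$. The slices $\{t=\mathrm{const}\}$ and the boundary are spacelike, and future directed causal curves can only leave through the boundary; see~\cite[Section~1.1]{PV1}. We choose these functions of $r$ to vanish near the trapped light rays.

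Fix $\Omega\in\mathbb R$ such that $E-\Omega k>0$ on all future directed trapped light rays, and replace $\varphi$ by $\varphi-\Omega t$. This determines the field $\partial_t$ used in the theorems. By Proposition~\ref{l:kds}, one can take $\Omega=a/(r_0^2+a^2)$ with any $r_0\in[r_-,r_+]$, as in~\cite{PV2}. For small $a$ one can therefore also take $\Omega=0$, as in~\cite{Dy12}.

For a stationary metric $g$, put
$$
P(\omega)=e^{i\omega t}\,\Box_g\,e^{-i\omega t},\qquad \mathcal X^s=\{u\in H^s(X)\mid P(0)u\in H^{s-1}(X)\}.
$$

\begin{prop}\label{l:fredholm}
Let $g$ be $C^2$-close to $g^\circ$ and $\nu>0$. For $s$ large, depending on $\nu$, the family $P(\omega):\mathcal X^s\to H^{s-1}(X)$ is holomorphic and Fredholm of index zero in $\{\Imag\omega>-\nu\}$. It is invertible when $\Imag\omega$ exceeds a constant $C_e$. The poles of the resolvent $P(\omega)^{-1}$ are the QNMs.
\end{prop}

This is proved in Section~\ref{s:outgoing}. The multiplicity of a QNM is $\frac1{2\pi i}\tr\oint P(\omega)^{-1}\partial_\omega P(\omega)\,d\omega$, taken over a small circle.

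\subsection{Reduction to the sphere}\label{s:reduction}

We treat two cases in parallel: the general case (G) of Theorem~\ref{t:kam}, and the symmetric case (S) of Theorem~\ref{t:sym}. In case (S) we restrict all operators to $\ker(D_\varphi-k)$, and all estimates are uniform in $k$.

Let $h>0$ be small and let $N_1$ be a large integer. We write $A\equiv B$ if $A-B=O(h^{N_1})$ on functions of frequency comparable to $h^{-1}$. In case (G), $N_1$ is fixed before $n$ and $\varepsilon$; in case (S) it is arbitrary. A constant $C$ in an exponent of $h$ never depends on $N_1$.

Let $(y,\eta)$ denote points of $T^*\mathbb S^2$, and put
$$
\tau=\eta_\varphi/|\eta|,\qquad F(\ell,k)=\ell f(k/\ell),\qquad \mathsf L=\sqrt{-\Delta_{\mathbb S^2}+1/4}.
$$
The spherical harmonic $Y_{lk}$ satisfies $\mathsf LY_{lk}=\ell Y_{lk}$, and we attach to it the value $\tau=k/\ell$. Let $\mathcal F_m$ be the operator with $\mathcal F_mY_{lk}=\mathcal F(m,l,k)Y_{lk}$.

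In Section~\ref{s:ladder} we construct first order pseudodifferential operators $Q_m$ on $\mathbb S^2$ with a common principal symbol $p_K>0$. The next two propositions are proved in Sections~\ref{s:radial} and~\ref{s:angular} respectively.

\begin{prop}[Radial lemma]\label{l:radial}
Fix $\nu_0$, and then $M$ and $s$ large. The following holds for the $Q_m$, and also for any conjugates of them by elliptic operators of order zero.

Let $\mathscr D$ be an open set on which $\omega=h^{-1}+O(1)$ and $\Imag\omega>-\nu_0-1$. For $0\leq m<M$, let $\Pi_m$ be the orthogonal projector onto a finite dimensional space $\mathcal E_m$ microlocalized on $\{p_K=1\}$, and let $G_m$ be an operator on $\mathcal E_m$. Assume that
\begin{equation}\label{e:hyp}
\Pi_mQ_m\equiv G_m\Pi_m,\qquad
\|\psi\|\leq Ch^{-2}\big(\|(Q_m-\omega)\psi\|+\|\Pi_m\psi\|\big)
\end{equation}
for $\omega\in\mathscr D$ and all $\psi$ of frequency comparable to $h^{-1}$.

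Then, for small $h$, there is a holomorphic family $E_{-+}(\omega)=O(h^{-C})$ of operators on $\bigoplus_m\mathcal E_m$ with these properties:
\begin{enumerate}
\item the QNMs in $\mathscr D$ are the zeros of $\det E_{-+}$, with multiplicities;
\item modulo $O(h^{N_1-C})$, the matrix $E_{-+}$ is block triangular with diagonal blocks $G_m-\omega$;
\item $\|P(\omega)^{-1}\|\leq Ch^{-C}(1+\|E_{-+}(\omega)^{-1}\|)$.
\end{enumerate}
\end{prop}

\begin{prop}[Angular lemma]\label{l:angular}
After conjugating the $Q_m$ by elliptic operators of order zero, we have the following for some $\mathcal F$ of the form~\eqref{e:F}.

1. In case (S), $Q_m\equiv\mathcal F_m$ and $p_K=F(|\eta|,\eta_\varphi)$, with $\partial_\ell F>0$.

2. In case (G), $f$ and $\beta$ are close to $f^\circ$ and $\beta^\circ$, and there is a compact $\mathscr G\subset[0,\nu_0]$ of measure at least $\nu_0-\delta_0$ with the following property. For $\gamma\in\mathscr G$ and $m<M$, the set
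$$
Z=\{\tau\mid(m+\tfrac12)\beta(\tau)=\gamma\}
$$
has at most $d_0$ points, where $d_0$ does not depend on $N_1$. For $\tau\in Z$ we have $p_K=F$ and $|\beta'|\geq c$, and for all $\tau$,
\begin{equation}\label{e:transversal}
|\gamma-(m+\tfrac12)\beta(\tau)|\geq c\min(1,\dist(\tau,Z)).
\end{equation}
Let $C_1$ be large and let $\Pi$ project onto the $Y_{lk}$ with $\dist(\tau,Z)\leq C_1h^{1/4}$. If $|\Imag\omega+\gamma|\leq3h^{1/4}$ and $\psi$ has frequency comparable to $h^{-1}$, then
\begin{equation}\label{e:angular}
\Pi Q_m\equiv\mathcal F_m\Pi,\qquad
\|(1-\Pi)\psi\|\leq Ch^{-1/4}\|(Q_m-\omega)\psi\|+O(h^{N_1})\|\psi\|.
\end{equation}
All constants are uniform in $\gamma$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:kam}]
We may assume that $N\geq3$. We work with the function $\mathcal F$ of Proposition~\ref{l:angular}; dropping the terms with $j>N$ changes it by $O(\ell^{-N})$.

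Take $\omega_0$ in~\eqref{e:region}, put $h=1/\Real\omega_0$, and let $\gamma\in\mathscr G$ be closest to $-\Imag\omega_0$. Let $\mathscr D$ be the disc of radius $h^2$ about $\omega_0$. Define $\mathcal E_m$ as the span of those $Y_{lk}$ for which $|\mathcal F(m,l,k)-\omega_0|\leq2h^2$, and put $G_m=\mathcal F_m$.

By~\eqref{e:transversal}, $\mathcal E_m$ lies in the range of $\Pi$ if $C_1$ is large. In particular it is microlocalized on $\{p_K=1\}$. On the orthogonal complement of $\mathcal E_m$ we have $\|(\mathcal F_m-\omega)^{-1}\|\leq h^{-2}$. Hence~\eqref{e:angular} implies~\eqref{e:hyp}.

We next bound $\dim\mathcal E_m$. Fix $\tau_0\in Z$. Where $\tau=\tau_0+o(1)$ and $hF=1+o(1)$, the differential of the map
$$
(l,k)\mapsto(\Real\mathcal F,\ h^{-1}\Imag\mathcal F)
$$
is within $o(1)$ of a fixed matrix, with rows $\nabla F$ and a nonzero multiple of $(-\tau_0,1)$. This matrix is invertible, since $\nabla F\cdot(1,\tau_0)=f>0$. Distinct lattice points there thus give pseudopoles at least $ch$ apart. Therefore $\sum_m\dim\mathcal E_m\leq d:=Md_0$.

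Proposition~\ref{l:radial} now gives
$$
\det E_{-+}(\omega)=\prod(\mathcal F(m,l,k)-\omega)+O(h^{N_1-C}),\qquad\omega\in\mathscr D,
$$
where the product has at most $d$ factors. Consider the union of the discs of radius $|\mathcal F|^{-N}$ centered at the pseudopoles. Outside this union the product is at least $ch^{Nd}$. Choose $N_1>Nd+C$.

If $\omega_0$ lies outside the union, it is not a QNM and the resolvent is polynomially bounded there. Otherwise the component containing $\omega_0$ consists of at most $d$ discs and lies in $\mathscr D$. By Rouch\'e's theorem it contains as many QNMs as pseudopoles. Matching them in each such component proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sym}]
Fix $k$. Since $\partial_\ell F\geq c$ and $\beta\geq c$, large pseudopoles with different $(m,l)$ are at least $c_0$ apart, with $c_0>0$ independent of $k$.

Take $\omega_0$ with large real part and $-\nu_0\leq\Imag\omega_0\leq C_e$, and put $h=1/\Real\omega_0$. Let $\mathscr D$ be the disc of radius $c_0/5$ about $\omega_0$, where we assume that $c_0<1$. Let $\mathcal E_m$ be spanned by the $Y_{lk}$ with $|\mathcal F(m,l,k)-\omega_0|\leq2c_0/5$. There is at most one such pair $(m,l)$, and~\eqref{e:hyp} holds because $Q_m\equiv\mathcal F_m$.

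If there is no such pair, then $\mathscr D$ contains no QNM of angular momentum $k$. If there is one, then $E_{-+}=\mathcal F(m,l,k)-\omega+O(h^{N_1-C})$ is a scalar. As $N_1$ is arbitrary, Rouch\'e's theorem finishes the proof.
\end{proof}

\section{Preliminaries}

\subsection{Pseudodifferential operators}\label{s:calculus}

We use classical operators on half-densities~\cite{Ho}, and write $\sub A$ for the subprincipal symbol. On functions of frequency comparable to $h^{-1}$ they act as semiclassical operators~\cite{DS,DZ}. If $A$ has principal symbol $p$ and $B$ is elliptic with principal symbol $e^{ib}$, then
\begin{equation}\label{e:conj}
\sub(BAB^{-1})=\sub A-H_pb.
\end{equation}
Similarly, if $A$ has order one and $b$ has negative order, conjugation by $1+i\,\mathrm{Op}(b)$ changes $A$ by $-\mathrm{Op}(H_pb)$ plus lower order terms.

If $v(\ell,k)$ is homogeneous, then $v(\mathsf L,D_\varphi)$ is pseudodifferential, with principal symbol $v(|\eta|,\eta_\varphi)$ and zero subprincipal symbol~\cite{Str,CdV}. The flows of $|\eta|$ and $\eta_\varphi$ define a torus action on $T^*\mathbb S^2\setminus0$, and we write $\langle\cdot\rangle$ for the average over it. An invariant smooth function is a smooth function of $(|\eta|,\eta_\varphi)$ up to the boundary $|\tau|=1$. In finite regularity, at most half of the derivatives are lost here.

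In case (G) the metric is smooth, but the trapped set is only finitely differentiable. So are the symbols and the canonical transformation built from it. We therefore stop all expansions after finitely many terms. The remainder estimates in the calculus of pseudodifferential and Fourier integral operators, and the sharp G\aa rding inequality, involve finitely many derivatives of the symbols and phases. By approximation, they remain valid with errors $O(h^{N_1})$ for data that are differentiable sufficiently often.

Our construction has finitely many steps, and each loses finitely many derivatives. So it suffices to take $n$ large, depending on $N_1$, $M$ and $s$. In case (G), \emph{smooth} will mean of class $C^{n'}$, where $n'$ is as large as the later steps require. \emph{Close} will mean at a $C^{n'}$ distance which tends to zero with $\varepsilon$.

\subsection{Outgoing estimates}\label{s:outgoing}

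For $\zeta\in T^*X\setminus0$, let $p_-(\zeta)<p(\zeta)$ be the two values of $\omega$ for which $\zeta-\omega\,dt$ is null. Then $p_-(\zeta)=-p(-\zeta)$, and $\phi_t=\exp(tH_p)$ is the flow of future directed light rays. It is defined for all $t\leq0$. We regard conic sets also as subsets of the compact space $S^*X$.

For $g^\circ$ the quantities $E,k,\lambda$ are conserved and extend across the horizons. They vanish simultaneously exactly on the conormal directions to the horizons. There $H_p\log|\zeta|$ is negative, being minus the surface gravity. So for small $c$ the set $\mathcal U=\{E^2+k^2+\lambda<c|\zeta|^2\}$ satisfies, with some $T_0$,
\begin{equation}\label{e:redshift}
\phi_{-t}(\zeta)\in\mathcal U,\quad|\phi_{-t}(\zeta)|>2|\zeta|\qquad\text{for }\zeta\in\overline{\mathcal U},\ t\in[T_0,2T_0].
\end{equation}
This property persists for nearby $g$. Define
$$
\mathcal L=\bigcap_{t\geq T_0}\phi_{-t}(\overline{\mathcal U}),\qquad
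\Gamma=\{\zeta\mid\phi_{-t}(\zeta)\notin\mathcal U\text{ for all }t\geq0\},\qquad
K=\bigcap_{t\geq0}\phi_{-t}(\Gamma).
$$
We call $K$ the trapped set. The following facts are consequences of compactness.
\begin{itemize}
\item As $t\to-\infty$, trajectories in $\Gamma$ tend to $K$. All others tend to $\mathcal L$, with $|\zeta|$ growing exponentially. In particular $p=0$ on $\mathcal L$.
\item A compact invariant set disjoint from $K$ lies in $\mathcal L$.
\item $K$ lies in any given neighborhood of $K^\circ$ if $g$ is close to $g^\circ$. Hence $p>0$ on $K$, and so on $\Gamma$.
\item Backward trajectories from points of $\Gamma$ close to $K$ stay close to $K$. Otherwise a limit of their exit points would lie on a complete trajectory in $\Gamma\setminus K$.
\end{itemize}
Put $\Sigma=K\cap\{p=1\}$ and $\Gamma^1=\Gamma\cap\{p=1\}$.

\begin{prop}\label{l:outgoing}
Let $s$ be as in Proposition~\ref{l:fredholm}, $\omega=h^{-1}+O(1)$ and $\Imag\omega>-\nu$. Let $B$ be a compactly microlocalized semiclassical pseudodifferential operator in the interior of $X$.

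1. If $B$ is microlocalized away from $\Gamma^1$, then there is $B_1$ of order zero, also microlocalized away from $\Gamma^1$, such that
$$
\|Bu\|\leq Ch^{-C}\|B_1P(\omega)u\|_{H^{s-1}}+O(h^\infty)\|u\|_{H^s}.
$$

2. If $B$ is elliptic on $\Sigma$, then $\|u\|_{H^s}\leq Ch^{-C}(\|P(\omega)u\|_{H^{s-1}}+\|Bu\|)$.
\end{prop}

\begin{proof}[Proof of Propositions~\ref{l:fredholm} and~\ref{l:outgoing}]
This is Vasy's argument~\cite[Section~2]{Va}, and we check its hypotheses. We use the elliptic, propagation, radial and hyperbolic estimates in the form given in~\cite[Appendix~E]{DZ}.

By~\eqref{e:redshift}, the sets $\pm\mathcal L$ at fiber infinity are radial sources for the two halves of the characteristic set, each oriented by its light rays. The high regularity radial estimate controls $u$ near $\pm\mathcal L$ in terms of $P(\omega)u$ alone. The low regularity estimate controls a solution of the adjoint equation there by its values in a punctured neighborhood. Both hold once $s$ exceeds a threshold, which depends only on the growth rate in~\eqref{e:redshift}, the first order terms, and a lower bound for $\Imag\omega$. Near $\partial X$ the operator is strictly hyperbolic with respect to $r$.

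For fixed $\omega$ the characteristic set consists of $\{p=0\}$ and its antipodal image. It misses $\Gamma$, so all its trajectories come from $\pm\mathcal L$. Those not contained in $\pm\mathcal L$ reach $\partial X$, by the second fact above. Propagating forward from $\pm\mathcal L$ for $P(\omega)$, and backward from $\partial X$ for its adjoint, we get the two Fredholm estimates.

The energy estimate shows that there is no kernel for $\Imag\omega>C_e$. The Laplace transform of forward solutions gives surjectivity for large $\Imag\omega$, so the index is zero. The resolvents for different $s$ agree by analytic continuation. Hence their finite rank Laurent coefficients have smooth range, and the poles are the QNMs.

The semiclassical characteristic set of $h^2P(\omega)$ is the closure of $\{p=1\}\cup\{p_-=1\}$. Its backward trajectories tend to $\Sigma$ if they lie in $\Gamma^1$, and to $\pm\mathcal L$ otherwise. The semiclassical versions of the same estimates give Proposition~\ref{l:outgoing}.
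\end{proof}

\section{Angular problem}\label{s:angular}

\subsection{Hamiltonian flow of the Kerr--de Sitter metric}

In this subsection $g=g^\circ$. Parametrize light rays by the Hamiltonian flow of one half of~\eqref{e:metric}, and put $z=\cos\theta$. Then $\dot r^2=V_r(r)$ and $\dot z^2=V_\theta(z)$, where
\begin{equation}\label{e:potentials}
\begin{aligned}
V_r&=(1+\alpha)^2W^2-\lambda\Delta_r=A_4r^4+A_2r^2+2M_0\lambda r-a^2A_0,\\
V_\theta&=A_0+A_2z^2-a^2A_4z^4,
\end{aligned}
\end{equation}
with
\begin{gather*}
A_4=(1+\alpha)^2E^2+\Lambda\lambda/3,\qquad A_0=\lambda-(1+\alpha)^2(aE-k)^2,\\
A_2=2(1+\alpha)^2aE(aE-k)-(1-\alpha)\lambda .
\end{gather*}
The description of the trapping in parts 1 and 2 below is known~\cite{PV1,PV2}. We include a short proof, since the same computation gives part 3.

\begin{prop}\label{l:kds}
1. The set $K$ consists of the light rays along which $r$ is a double root of $V_r$ in $(r_-,r_+)$. For these rays, $V_r''>0$ at that root and $W>0$ on $[r_-,r_+]$.

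2. The projection $K\to T^*\mathbb S^2\setminus0$ is a symplectomorphism. The flow is hyperbolic transversally to $K$, with trivial stable and unstable line bundles.

3. The function $k|_\Sigma$ has exactly two critical circles, and both are nondegenerate.
\end{prop}

\begin{proof}
1. Light rays beyond the horizons leave $X$, and those on a horizon cross it unless they lie in $\mathcal L$. So $K$ lies over a compact subset of $(r_-,r_+)$. If $\lambda=0$, then $W=E(r^2+a^2z^2)\neq0$ and the ray is not trapped. So $\lambda>0$, and $V_r>0$ just outside $[r_-,r_+]$.

The roots of $V_r$ sum to zero. Hence $V_r$ has either zero or two roots in $[r_-,r_+]$, counted with multiplicity. Along a trapped ray, the infimum and supremum of $r$ are roots, and $V_r\geq0$ between them. They therefore coincide, and they form a double root with $V_r''>0$. There are no other roots, so $(1+\alpha)^2W^2=V_r+\lambda\Delta_r>0$ on $[r_-,r_+]$. The sign of $W$ is fixed by the time orientation. Conversely, a ray sitting at a double root is trapped.

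2. On $K$ we have $\eta\neq0$, because $dt$ is timelike. The equations $\xi_r=0$, $\partial_r(W^2/\Delta_r)=0$, $G^\circ=0$ have an invertible triangular Jacobian in $(\xi_r,r,E)$. So the projection is a homogeneous local diffeomorphism, hence a covering. It preserves the Liouville form since $\xi_r=0$.

Over a pole $k=0$, and $r$ is a critical point of $(r^2+a^2)^2/\Delta_r$. By part 1 every such point is a strict minimum, so there is exactly one. The covering thus has one sheet. Hyperbolicity follows from $\ddot r=V_r'/2$; the exponent in this parametrization is $(V_r''/2)^{1/2}$, and $dr$ trivializes both line bundles.

3. The equation $V_r'=4A_4r^3+2A_2r+2M_0\lambda=0$ shows that $A_2<0$ on $K$. At a critical point of $k|_\Sigma$, the field $H_p$ is a multiple of $\partial_\varphi$, so $z$ is constant along the ray. This cannot happen at a pole. Hence $z$ is a double root of $V_\theta$, and~\eqref{e:potentials} forces $z=0$.

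Near such a point $\Sigma$ is the zero set of
$$
\Phi=(\Delta_\theta\sin\theta\,\xi_\theta)^2-V_\theta(z),
$$
where $E=1+\Omega k$ and $\lambda$ is the value for which $V_r$ has a double root. Since $dt$ is timelike, $\Phi$ is a nonvanishing multiple of $p|_K-1$. So $d\Phi\neq0$, which at $z=\xi_\theta=0$ means that $\partial_k\Phi\neq0$. The Hessian of $\Phi$ in $(z,\xi_\theta)$ is definite, so the circle is a nondegenerate extremum of $k$. Finally, a Morse function without saddles on the connected surface $\Sigma/\mathbb S^1$ has two critical points.
\end{proof}

Let $T$ be the period in $t$ of the $\theta$-oscillation of a trapped ray, and let $\beta^\circ$ be its Lyapunov exponent in $t$. Both are constant on each invariant torus, and they depend analytically on the torus.

\begin{prop}\label{l:twist}
If $a\neq0$, then neither $T$ nor $\beta^\circ$ is constant.
\end{prop}

\begin{proof}
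We continue both functions analytically towards the event horizon. Up to scaling, the trapped rays at radius $r$ have
$$
E=\Delta_r',\qquad W=4r\Delta_r,\qquad\lambda=16(1+\alpha)^2r^2\Delta_r .
$$
Since $a\neq0$, this determines $k$, so the tori correspond to a nondegenerate interval of values of $r$. The formulas make sense for all $r\in(r_-,r_+)$, and $V_r''>0$ there by the argument above.

The polynomial $A_4u^2+A_2u-a^2A_0$ equals $-a^2V_\theta(z)$ at $u=-a^2z^2$, and equals $-2M_0\lambda r<0$ at $u=r^2$. Its roots thus satisfy $u_1<r^2<u_2$. Substitute $u=u_1\sin^2\psi$. Then $dz/\sqrt{V_\theta}$ becomes $d\mathfrak m=(A_4(u_2-u))^{-1/2}d\psi$, with $\psi\in[0,2\pi]$. Let $\mathfrak m$ be the total mass of this measure. Computing $\dot t$ from~\eqref{e:metric}, we find
$$
\frac T{(1+\alpha)^2}=4r(r^2+a^2)\,\mathfrak m+\int\frac{E(r^2-u)-4r\Delta_r}{1-\Lambda u/3}\,d\mathfrak m,\qquad
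\beta^\circ=\Big(\frac{V_r''}2\Big)^{1/2}\frac{\mathfrak m}T .
$$
Since $u<r^2<3/\Lambda$, the functions $\mathfrak m$ and $T$ are analytic on $(r_-,r_+)$.

Let $r\downarrow r_-$. Then $u_1,u_2\to r_-^2$ and $u_2-u_1\asymp(r-r_-)^{1/2}$, so $\mathfrak m\asymp|\log(r-r_-)|$. The integral has a positive finite limit, because $0<r^2-u<u_2-u$, $E\to\Delta_r'(r_-)>0$, and $\Delta_r\mathfrak m\to0$. Hence $T\to\infty$.

Moreover $V_r''$ is a polynomial in $r$, positive at $r_-$. So $1/\beta^\circ$ is the sum of a function analytic at $r_-$ and a term $(c+o(1))/\mathfrak m$ with $c>0$. This term tends to zero more slowly than any power of $r-r_-$, so the sum is not constant.
\end{proof}

\subsection{Persistence of the trapped set}\label{s:persistence}

We use the following results of Hirsch, Pugh and Shub~\cite[Theorem~4.1]{HPS}. Consider a compact invariant $C^1$ manifold of a smooth flow, whose transversal rates of expansion and contraction exceed $n$ times the tangential ones. Then it is $C^n$. So is its local unstable manifold, which consists of the points whose backward orbits stay nearby. Under a $C^n$-small change of the flow, both manifolds persist and change little in $C^n$, and the new invariant manifold is the maximal invariant set in a fixed neighborhood. By Section~\ref{s:outgoing}, in our setting these two manifolds are $K$ and the part of $\Gamma$ near $K$.

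\begin{prop}\label{l:persistence}
In both cases, $K$ is smooth, and near $K$ the set $\Gamma$ is a smooth coorientable hypersurface. There is a homogeneous symplectomorphism $\kappa_0:T^*\mathbb S^2\setminus0\to K$. Moreover,
\begin{equation}\label{e:growth}
\|d\phi_t|_{T\Sigma}\|\leq Ce^{\epsilon|t|}.
\end{equation}
In case (S) this holds for every $\epsilon>0$, the map $\kappa_0$ commutes with rotations, and Proposition~\ref{l:kds}(3) remains true. In case (G), $\epsilon$ tends to zero with $\varepsilon$, and $K,\Gamma,\kappa_0$ are close to those of $g^\circ$.
\end{prop}

\begin{proof}
Suppose first that $g$ is axisymmetric, that $K$ is a $C^2$ symplectic manifold, and that Proposition~\ref{l:kds}(3) holds. We show~\eqref{e:growth} for every $\epsilon$.

On a regular level of $k|_\Sigma$, the map $d\phi_t$ preserves $dk$ and the frame $H_p,\partial_\varphi$ of its kernel. On a critical circle it preserves $\partial_\varphi$ and the Hessian of $k$, which is definite modulo $\partial_\varphi$. So $d\phi_t$ grows at most linearly along each orbit. Each point therefore has a neighborhood and a time $t_0>0$ for which $\|d\phi_{t_0}\|<e^{\epsilon t_0}$ on that neighborhood. Taking a finite cover and concatenating gives~\eqref{e:growth} for $t>0$. The case $t<0$ is the same.

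This applies to $g^\circ$. So the persistence theorem holds there for every $n$, which gives the claims on $K$ and $\Gamma$ in case (G). The bound~\eqref{e:growth} follows because an estimate on $d\phi_{\pm t_0}$ for one large $t_0$ is stable.

In case (S) the flow is $C^2$-close to that of $g^\circ$. Hence $K$ is rotation invariant and $C^2$-close to $K^\circ$. It is still symplectic, and the Morse property of $k$ on $\Sigma/\mathbb S^1$ persists. By the first step,~\eqref{e:growth} holds for every $\epsilon$. Therefore $K$ and $\Gamma$ are $C^n$ for every $n$.

Finally, write $K$ as a graph over $K^\circ$ in a homogeneous, rotation invariant tubular neighborhood. Then $T^*\mathbb S^2\setminus0$ carries two nearby homogeneous Liouville forms $\sigma_0,\sigma_1$. Put $\sigma_t=(1-t)\sigma_0+t\sigma_1$. The flow of the field $Y_t$ defined by $\iota_{Y_t}d\sigma_t=\sigma_0-\sigma_1$ gives $\kappa_0$.
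\end{proof}

\subsection{Action variables and invariant tori}\label{s:tori}

Put $p_K=p\circ\kappa_0$. We now improve the choice of $\kappa_0$. The next statement is close to the construction of global actions in~\cite{CdV}.

\begin{prop}\label{l:actions}
In case (S), we can choose $\kappa_0$ so that $p_K=F(|\eta|,\eta_\varphi)$. Here $F$ is smooth on $\{|k|\leq\ell\}\setminus0$, and $\partial_\ell F=2\pi/T$, where $T$ is the period of the flow modulo rotations.
\end{prop}

\begin{proof}
Each regular level of $k=\eta_\varphi$ in $\{p_K=1\}$ is a torus. It bounds two solid tori, containing the circles $Z_+$ and $Z_-$ where $k$ is maximal and minimal. Let $2\pi I_\pm$ be the actions of their meridians, oriented along the flow modulo rotations. Extend $I_\pm$ and $Z_\pm$ homogeneously.

By the Arnold--Liouville theorem, $I_\pm$ is a function of $(p_K,k)$ with $\partial_{p_K}I_\pm=T/2\pi$, and $(I_\pm,k)$ generates a free torus action on the regular set. Near $Z_\pm$, the number $2\pi I_\pm$ is the area enclosed by a level curve around a nondegenerate minimum in the reduced phase plane. So $I_\pm$ is a smooth function of $(p_K,k)$ up to $Z_\pm$, where it vanishes together with $dI_\pm$; see~\cite[Section~2.4]{Dy12}.

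Up to radial projection, the two solid tori bounded by $\{k=0\}$ do not depend on $p_K$. Neither do the orientations of their meridians, since the Liouville form is positive on $H_{p_K}$. For $p_K=|\eta|$ we have $I_\pm=|\eta|\mp k$. Hence $I_--I_+=2k$ in general, and
$$
L:=I_++k=I_--k
$$
is smooth everywhere. It increases with $p_K$ and equals $|k|$ on $Z_\pm$, and $L=p_K\,\partial_{p_K}L>0$ where $k=0$. So $L>|k|$ away from $Z_\pm$. The flow of $L$ is a free circle action, also on $Z_\pm$, where it is a rotation.

The quotient of $\{L=1\}$ by this action is a compact connected symplectic surface. On it $k$ generates an effective circle action with moment image $[-1,1]$. By~\cite{De}, it is isomorphic to the corresponding quotient for $L=|\eta|$, which is a sphere. The Liouville forms are connections on the two circle bundles over this sphere, with equal curvatures. As the sphere is simply connected, the bundles with connection are isomorphic.

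Extending the isomorphism homogeneously, we get a symplectomorphism which takes $(|\eta|,\eta_\varphi)$ to $(L,k)$. Solving for $p_K$ in terms of $(L,k)$ gives $F$.
\end{proof}

For $g^\circ$ this defines $F^\circ(\ell,k)=\ell f^\circ(k/\ell)$, with $f^\circ$ analytic on $(-1,1)$. Since $\partial_\ell F^\circ=f^\circ-\tau(f^\circ)'$, Proposition~\ref{l:twist} shows that for $a\neq0$, both $(f^\circ)''$ and $(\beta^\circ)'$ have only isolated zeros.

In case (G), fix a small $\delta_1>0$. Choose a finite union $\mathscr I\subset(-1,1)$ of short disjoint compact intervals, of measure at least $2-\delta_1$, on which neither of these two functions vanishes. We may assume that $p_K$ is close to $F^\circ(|\eta|,\eta_\varphi)$.

\begin{prop}\label{l:kam}
In case (G), we can change $\kappa_0$ by a map close to the identity so that the following holds. There is a perfect set $\mathscr C$ in the interior of $\mathscr I$, of measure at least $2-3\delta_1$, such that on the cone $\mathcal C=\{\tau\in\mathscr C\}$,
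$$
p_K=F:=\langle p_K\rangle,\qquad|q\cdot\nabla F|\geq c|q|^{-2}\quad\text{for }q\in\mathbb Z^2\setminus0 .
$$
The constant $c$ and the distance from $\mathscr C$ to $\partial\mathscr I$ are bounded below in terms of $g^\circ$ and $\delta_1$.
\end{prop}

Since $\mathscr C$ has no isolated points, Rolle's theorem shows that a smooth function vanishing on $\mathcal C$ vanishes there together with all its derivatives.

\begin{proof}
We use P\"oschel's theorem~\cite{Po} in the following form. Let $H^0(I)$ be analytic, with $\nabla H^0$ a diffeomorphism, and let $H(I,\vartheta)$ be close to $H^0$ in $C^n$, where $\vartheta\in\mathbb T^2$ and $n$ is large. Then there is a map $\Phi(\varpi,\vartheta)$, close in $C^{n'}$ to $((\nabla H^0)^{-1}(\varpi),\vartheta)$, with the following property. If $\varpi$ stays away from the boundary of the frequency domain and $|q\cdot\varpi|\geq c|q|^{-2}$ for all $q\neq0$, then $\Phi(\varpi,\cdot)$ parametrizes an invariant torus of $H$ on which the flow is linear with frequency $\varpi$.

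Take homogeneous action-angle coordinates with $I=(|\eta|,\eta_\varphi)$. Put $H=p_K^2/2$ and $H^0=(F^\circ)^2/2$. The Hessian of $H^0$ has determinant $(f^\circ)^3(f^\circ)''$, so the theorem applies near each component of $\{1\}\times\mathscr I$. Restrict it to the frequencies $\varpi(\tau)=\nabla H^0(1,\tau)$, whose slope has nonzero derivative. For small $c$, they satisfy the Diophantine condition on a compact set $\mathscr C_0$ in the interior of $\mathscr I$, of measure at least $2-2\delta_1$.

The tori $\Phi(\varpi(\tau),\cdot)$ are graphs $I=I(\tau,\vartheta)$. Let $J(\tau)$ be the mean of $I$ in $\vartheta$, and put $w=\Delta_\vartheta^{-1}\operatorname{div}_\vartheta I$. For $\tau\in\mathscr C_0$ the torus is Lagrangian, since the symplectic form on it is exact and invariant under an irrational flow. Hence $I=J+\partial_\vartheta w$ for these $\tau$.

The curve $J(\tau)$ is close to $(1,\tau)$. So we can regard $w$ as a function of $(J,\vartheta)$, homogeneous of degree one in $J$; it is close to zero. Cut it off near $\partial\mathscr I$. Then $J\cdot\vartheta+w$ generates a homogeneous symplectomorphism of $T^*\mathbb S^2\setminus0$ close to the identity.

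Let $\mathscr C$ be the set of slopes of $J(\mathscr C_0)$, with a countable subset removed to make it perfect. In the new coordinates $p_K$ does not depend on $\vartheta$ on $\mathcal C$. So $p_K-F$ vanishes there with its derivatives, and the flow on these tori has frequency $\nabla F$. This vector is a multiple of $\varpi$, with a factor bounded away from zero.
\end{proof}

\subsection{Averaging}\label{s:averaging}

In case (S), let $\mathcal C$ be the whole cone. We claim that for each smooth homogeneous $v$, rotation invariant in case (S), there is a smooth $b$ of the same degree with
\begin{equation}\label{e:cohom}
H_{p_K}b=v-\langle v\rangle\quad\text{on }\mathcal C.
\end{equation}
In case (S), $H_{p_K}$ acts on invariant functions as $\partial_\ell F\cdot H_{|\eta|}$, and we take
$$
b=\frac1{2\pi\,\partial_\ell F}\int_0^{2\pi}t\,(v-\langle v\rangle)\circ\exp(tH_{|\eta|})\,dt .
$$
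In case (G), let $\hat v_q$ be the Fourier coefficients of $v$ in the angles, and take
$$
b=\chi(\tau)\sum_{q\neq0}\frac{\chi_0(|q|^2\,q\cdot\nabla F)}{i\,q\cdot\nabla F}\,\hat v_q\,e^{iq\cdot\vartheta}.
$$
Here $\chi$ is supported in $\mathscr I$ and equals one near $\mathscr C$, while $\chi_0$ is even, vanishes near zero and equals one outside $(-c,c)$. This loses finitely many derivatives. If $v-\langle v\rangle$ is close to zero, then so is $b$.

Near $K$, choose a defining function $\xi$ of $\Gamma$ which is homogeneous of degree one. Then
\begin{equation}\label{e:mu}
H_p\xi=-\mu\xi
\end{equation}
for some $\mu$ of degree zero. We identify $\mu|_K$ with a function on $T^*\mathbb S^2\setminus0$ and put $\beta(\tau)=\langle\mu\rangle$. On $\mathcal C$ this is the transversal Lyapunov exponent, so it is positive.

In case (S), take $\xi$ rotation invariant and multiply it by $e^b$, where $b$ solves~\eqref{e:cohom} with $v=\mu$. This makes $\mu|_K=\beta$. In case (G), take $\xi$ close to the function just chosen for $g^\circ$. Then $\mu|_K$ and $\beta$ are close to $\beta^\circ$. In both cases $\mu>0$ on $K$.

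We show in Section~\ref{s:ladder} that
\begin{equation}\label{e:subQ}
\sub Q_m=-i(m+\tfrac12)\mu|_K,
\end{equation}
and that $Q_m$ commutes with $D_\varphi$ in case (S).

\begin{prop}\label{l:averaging}
After a conjugation, $Q_m\equiv\mathcal F_m+R_m$. Here $\mathcal F$ has the form~\eqref{e:F}, and all terms of the symbol of $R_m$ vanish on $\mathcal C$; in case (S), $R_m=0$. In case (G), the new subprincipal symbol is $-i(m+\frac12)\tilde\mu$, where $\tilde\mu$ is real, close to $\beta^\circ$, and equal to $\beta$ on $\mathcal C$.
\end{prop}

\begin{proof}
Start from $Q_m=F(\mathsf L,D_\varphi)+R+R'$. Here $R$ quantizes $p_K-F$ with zero subprincipal symbol, and $R'$ has order zero and principal symbol~\eqref{e:subQ}.

Suppose that $R'$ has order $-j$ and principal symbol $v$, and solve~\eqref{e:cohom}. Conjugate by an operator with symbol $e^{ib}$ if $j=0$, and $1+ib$ if $j>0$. By Section~\ref{s:calculus}, this replaces $v$ by $v-H_{p_K}b$, which is $\langle v\rangle$ plus a function vanishing on $\mathcal C$. Add the first term to the function of $(\mathsf L,D_\varphi)$ and the second to $R$. What remains has order $-j-1$, and we iterate.

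Only the first step changes the subprincipal symbol. It gives $f_{m,1}=-i(m+\frac12)\beta$ and $\tilde\mu=\mu-H_{p_K}b$, where $b$ solves~\eqref{e:cohom} for $v=\mu$. This $b$ is real and close to zero.
\end{proof}

\subsection{Estimates between the tori}

\begin{proof}[Proof of Proposition~\ref{l:angular}]
Part 1 follows from Propositions~\ref{l:actions} and~\ref{l:averaging}. For part 2, let $\delta_2>0$ be small. Let $\mathscr G$ consist of those $\gamma\in[0,\nu_0]$ such that for all $m<M$,
\begin{gather}
\label{e:good1}\dist\big(\gamma,\ (m+\tfrac12)\beta^\circ([-1,1]\setminus\mathscr I)\big)\geq\delta_2,\\
\label{e:good2}\gamma\notin(m+\tfrac12)\beta(\operatorname{int}\mathscr I\setminus\mathscr C).
\end{gather}
For small $\varepsilon$ the function $\beta$ is strictly monotone on each component of $\mathscr I$, so $\mathscr G$ is compact. Its complement has measure at most $C\delta_1+Cd_0\delta_2$, where $d_0$ is the number of components of $\mathscr I$ and $C$ depends only on $g^\circ$ and $M$. We choose $\delta_1$ and then $\delta_2$ to make this less than $\delta_0$.

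Fix $\gamma\in\mathscr G$ and $m<M$. By~\eqref{e:good1} and~\eqref{e:good2}, $Z\subset\mathscr C$, and $Z$ has at most one point in each component of $\mathscr I$. Consider the function
$$
v=\gamma-(m+\tfrac12)\tilde\mu\quad\text{on }T^*\mathbb S^2\setminus0 .
$$
For $\tau$ outside the interior of $\mathscr I$, we have $|v|\geq\delta_2/2$, and $v$ has the sign of $\gamma-(m+\frac12)\beta$. On each component of $\mathscr I$, the derivative $\partial_\tau v$ at fixed angles has constant sign and $|\partial_\tau v|\geq c$.

If the component contains a point of $Z$, then $v$ vanishes on the whole corresponding torus, because $\tilde\mu=\beta$ on $\mathcal C$. If it does not, then $v$ has the same sign at its two ends. It follows that
\begin{equation}\label{e:sign}
|v|\geq c\min(1,\dist(\tau,Z)),
\end{equation}
and that $v$ has constant sign over each component of $[-1,1]\setminus Z$. The same argument with $\beta$ in place of $\tilde\mu$ gives~\eqref{e:transversal}.

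Put $\mathsf S=D_\varphi\mathsf L^{-1}$; its principal symbol is $\tau$. Let $\chi(\tau)$ be a cutoff with $\chi^{(j)}=O(h^{-j/4})$. On our frequency range $\chi(\mathsf S)$ is pseudodifferential in the class $S_{1/4}$, and it commutes with $\mathcal F_m$; see~\cite[Chapters~7--8]{DS}.

The symbol of $R_m$ vanishes at $\tau\in Z$ to an order which we can take as high as we like. So $\chi(\mathsf S)R_m\equiv0$ if $\chi$ is supported within $O(h^{1/4})$ of $Z$. This gives the first statement in~\eqref{e:angular}. For the same reason $[\chi(\mathsf S),Q_m]\equiv0$ if $\chi'$ is supported within $O(h^{1/4})$ of $Z$.

Now fix a component of $[-1,1]\setminus Z$. Take $\chi$ supported in it, equal to one where $\dist(\tau,Z)\geq C_1h^{1/4}$ and to zero where $\dist(\tau,Z)\leq C_1h^{1/4}/2$. The operator $\frac1{2i}(Q_m-Q_m^*)+\gamma$ has order zero and principal symbol $v$. By~\eqref{e:sign} and the sharp G\aa rding inequality in $S_{1/4}$, the function $\psi'=\chi(\mathsf S)\psi$ satisfies
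$$
\big|\Imag\langle(Q_m-\omega)\psi',\psi'\rangle\big|\geq\big(\tfrac c4C_1h^{1/4}-3h^{1/4}-O(h^{1/2})\big)\|\psi'\|^2-O(h^{2N_1+1})\|\psi\|^2 .
$$
Take $C_1$ large, commute $\chi(\mathsf S)$ with $Q_m$, and sum over the components. This gives the second statement in~\eqref{e:angular}.
\end{proof}

\section{Radial problem}\label{s:radial}

In case (S), all functions, maps and operators in this section are chosen to be rotation invariant. For operators this is achieved exactly by averaging over rotations.

\subsection{Normal form near the outgoing tail}\label{s:ladder}

We first extend $\kappa_0$. Since $K$ is symplectic, $H_\xi$ is transversal to $K$. Choose a conic hypersurface through $K$ transversal to $H_\xi$. Define $x$ by requiring that $x=0$ on it and $H_\xi x=1$. The flows of $H_x$ and $H_\xi$ commute. As in the proof of Darboux's theorem,
$$
\kappa(x,\xi,y,\eta)=\exp(xH_\xi)\exp(-\xi H_x)\,\kappa_0(y,\eta)
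$$
is a homogeneous symplectomorphism from
$$
\mathcal V=\{|x|<3x_0,\ |\xi|<3x_0|\eta|\}\subset T^*(\mathbb R\times\mathbb S^2)
$$
onto a neighborhood of $K$, for small $x_0$.

In these coordinates $\Gamma=\{\xi=0\}$ and $K=\{x=\xi=0\}$. Both sets are invariant, so by~\eqref{e:mu},
\begin{equation}\label{e:pform}
p=p_K(y,\eta)+\xi\,\mathsf c,\qquad\mathsf c|_K=0,\qquad\partial_x\mathsf c|_K=\mu .
\end{equation}
We take $x_0$ so small that $c_0\leq\partial_x\mathsf c\leq2\max_K\mu$ on $\Gamma\cap\mathcal V$, where $c_0=\frac12\min_K\mu$.

Next we reduce to a first order operator. Multiply $P(\omega)$ on both sides by the positive function which makes the coefficient of $\omega^2$ equal to one. Since $\Box_g$ is real and symmetric, the resulting operator on half-densities has Weyl symbol $(\omega-p)(\omega-p_-)$ modulo terms of order zero. As $p\neq p_-$, we can solve order by order for first order operators $Q,Q'$, independent of $\omega$, with principal symbols $p,p_-$ and
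\begin{equation}\label{e:factor}
P(\omega)\equiv(\omega-Q')(\omega-Q).
\end{equation}
Comparing the terms of order one at $\omega=p$ gives $\sub Q=\frac1{2i}H_p\log(p-p_-)$. By~\eqref{e:conj}, conjugation by an operator with symbol $(1-p_-/p)^{1/2}$ removes this term near $K$.

The set $\mathcal V$ retracts onto $S^*\mathbb S^2$, whose first integer cohomology vanishes. So the Maslov bundle of the graph of $\kappa$ has a locally constant nonzero section. Quantize $\kappa^{-1}$ by a Fourier integral operator whose principal symbol is this section times the symplectic half-density. Conjugation by it transports both the principal and the subprincipal symbol~\cite[Theorem~25.2.4]{Ho}. In case (S), a rotation multiplies the section by a fourth root of unity which depends continuously on the angle. The section is thus invariant, and averaging over rotations preserves the principal symbol.

Combining the two conjugations, we get an elliptic $U$ such that $Q^{(0)}=UQU^{-1}$ has principal symbol~\eqref{e:pform} and zero subprincipal symbol on $\mathcal V$.

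The construction of the following operators $\Theta_m$ is a version of the one in~\cite{Dy16}.

\begin{prop}\label{l:ladder}
For $0\leq m\leq M$ there exist operators $E_m$ and $C_m$ of order zero on $\mathcal V$, and $Q_m$ of order one on $\mathbb S^2$, with the following properties. The $E_m$ are elliptic, $C_m$ has principal symbol $\mathsf c$, and $Q_m$ has principal symbol $p_K$ and satisfies~\eqref{e:subQ}. If $\Theta_0=E_0$ and $\Theta_{m+1}=E_{m+1}D_x\Theta_m$, then
\begin{equation}\label{e:ladder}
\Theta_mQ^{(0)}\equiv(Q_m+C_mD_x)\Theta_m\quad\text{on }\mathcal V.
\end{equation}
\end{prop}

\begin{proof}
We first solve a transport equation, as in~\cite[Lemma~5.2]{Dy15a}. Let $v$ be smooth and homogeneous on $\Gamma\cap\mathcal V$, with $v|_K=0$. Put
$$
b=\int_{-\infty}^0v\circ\phi_t\,dt .
$$
On $\Gamma$ the variables $(y,\eta)$ move by the flow of $p_K$. By~\eqref{e:growth}, the derivatives of order $j$ of this flow are $O(e^{j\epsilon|t|})$.

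The remaining variable satisfies $\dot x=\mathsf c$, where $\mathsf c=0$ at $x=0$ and $\partial_x\mathsf c\geq c_0$. Differentiate this equation with respect to the initial point. Every inhomogeneous term contains $x(t)$ or one of its lower derivatives as a factor. By induction, the derivatives of order $j$ of $x(t)$ are $O(e^{-(c_0-j\epsilon)|t|})$ for $t\leq0$, as long as $j\epsilon<c_0$. The same bound holds for $v\circ\phi_t$. Hence $b$ is smooth, $b|_K=0$ and $H_pb=v$ on $\Gamma$.

Now let $A$ be any operator with principal symbol~\eqref{e:pform}. Suppose that $A=A_K+CD_x+R$, where $A_K$ acts in $y$ only and $R$ has order $-j$ and principal symbol $v$. This holds for $j=0$. Solve $H_pb=v-v|_K$ on $\Gamma$, extend $b$ independently of $\xi$, and conjugate by an operator with symbol $e^{ib}$ or $1+ib$.

The new remainder has principal symbol $v|_K$ plus a multiple of $\xi$. We absorb these two terms into $A_K$ and $C$, and iterate. This gives an elliptic $E$ with $EAE^{-1}\equiv A_K+CD_x$. The subprincipal symbol on $K$ is unchanged, since $b|_K=0$.

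Apply this to $Q^{(m)}$, to get $E_mQ^{(m)}\equiv(Q_m+C_mD_x)E_m$, and put $Q^{(m+1)}=Q_m+D_xC_m$. Then $D_x(Q_m+C_mD_x)=Q^{(m+1)}D_x$, which gives~\eqref{e:ladder} by induction. Finally, on $\Gamma$ we have
\begin{equation}\label{e:half}
\sub(C_mD_x)=\tfrac i2\partial_x\mathsf c,\qquad\sub(D_xC_m)=-\tfrac i2\partial_x\mathsf c .
\end{equation}
So $\sub Q_0=-\frac i2\mu$ and $\sub Q_{m+1}=\sub Q_m-i\mu$, which is~\eqref{e:subQ}.
\end{proof}

Operators acting in $y$ commute with $D_x$. Hence conjugating $Q_m$, for $m<M$, only changes the choice of the $E_m$ and $C_m$ in~\eqref{e:ladder}.

\subsection{Construction of the Grushin problem}

\begin{proof}[Proof of Proposition~\ref{l:radial}]
By~\eqref{e:subQ} and~\eqref{e:half}, we can fix $M$, depending only on $\nu_0$ and on the bounds for $\mu$, such that
\begin{equation}\label{e:damped}
\Imag\sub(Q_M+C_MD_x)\leq-\nu_0-3\quad\text{on }\Gamma\cap\mathcal V.
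\end{equation}

Take $\chi_1\in C_0^\infty(-2x_0,2x_0)$ equal to one on $[-x_0,x_0]$, and put $\mathcal Iv=i\chi_1\int_0^xv\,dx$. Define $J_m$ on $\mathcal E_m$ by
$$
J_mz=E_0^{-1}\,\mathcal I\,E_1^{-1}\cdots\mathcal I\,E_m^{-1}\big(\chi_1(x)z(y)\big).
$$
The operator $\mathcal I$ commutes with operators in $y$, and it inverts $D_x$ up to the cutoff. So it preserves microlocalization on $\{\xi=0,\ p_K=1\}$. Hence $J_mz$ is microlocalized on this set, and on $\{|x|<x_0\}$,
\begin{equation}\label{e:J}
\Theta_mJ_mz\equiv z,\qquad\Theta_jJ_mz\equiv0\quad\text{for }j>m.
\end{equation}

Let $A$ be a compactly microlocalized cutoff in $\kappa(\mathcal V\cap\{|x|<2x_0\})$, equal to the identity microlocally near $\Gamma^1\cap\{|x|\leq x_0\}$. Put
$$
R_-w=(\omega-Q')U^{-1}\sum_{m<M}J_mw_m,\qquad
R_+u=\big(\Pi_m(\Theta_mUAu)|_{x=0}\big)_{m<M},
$$
and consider the problem
\begin{equation}\label{e:grushin}
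P(\omega)u+R_-w=\mathsf f,\qquad R_+u=z,\qquad u\in\mathcal X^s,\quad w,z\in\bigoplus_m\mathcal E_m.
\end{equation}

Fix $m\in\{-1,\dots,M-1\}$ and put
$$
\mathsf e=\|\mathsf f\|_{H^{s-1}}+\sum_{j>m}\|z_j\|+h^{N_1}(\|u\|_{H^s}+\|w\|).
$$
We write $v\approx0$ if the norm of $v$ is $O(h^{-C}\mathsf e)$. For functions on $\mathbb R\times\mathbb S^2$ we mean the $L^2$ norm on compact subsets of $\{|x|<x_0\}$. Our functions have frequency $O(h^{-1})$, so their derivatives and traces then obey bounds of the same type.

Put $v_j=\Theta_jUAu$. We claim that
\begin{equation}\label{e:claim}
v_j\approx0,\quad w_j\approx0\quad\text{for }j>m,\qquad\text{and}\qquad w_m\approx(G_m-\omega)z_m\quad\text{if }m\geq0 .
\end{equation}

The term $R_-w$ is microlocalized on $\Gamma^1$. By Proposition~\ref{l:outgoing}(1), each $v_j$ is therefore microlocalized in any fixed neighborhood of $\{\xi=0,\ p_K=1\}$, up to an error $\approx0$. The operator $\omega-Q'$ is elliptic there. So~\eqref{e:factor},~\eqref{e:ladder} and~\eqref{e:J} give
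\begin{equation}\label{e:system}
(\omega-Q_j-C_jD_x)v_j+\sum_{j\leq i<M}\Theta_jJ_iw_i\approx0 .
\end{equation}

\noindent\textbf{Step 1: the level $j=M$.} Here the sum in~\eqref{e:system} is empty. Take $\chi\in C_0^\infty(-x_0,x_0)$, nonnegative, equal to one near zero and nonincreasing in $|x|$. Pair~\eqref{e:system} with $\chi^2v_M$ and take the imaginary part. The result is a quadratic form in $v_M$, of order zero, with principal symbol
$$
H_p\chi^2+2\chi^2\big(\Imag\sub(Q_M+C_MD_x)-\Imag\omega\big).
$$
On $\Gamma$ we have $H_px=\mathsf c$, and $x\,\mathsf c>0$ for $x\neq0$. So by~\eqref{e:damped}, this symbol is at most $-\chi^2$ near $\Gamma$. The sharp G\aa rding inequality gives
$$
\|\chi v_M\|\leq Ch^{1/2}\|\tilde\chi v_M\|+O(h^{-C}\mathsf e)
$$
for any cutoff $\tilde\chi$ of the same type which equals one near the support of $\chi$. Iterating this $2N_1$ times with nested cutoffs, we get $v_M\approx0$.

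\noindent\textbf{Step 2: descent.} Let $\max(m,0)\leq j<M$. Assume that $v_{j+1}\approx0$, and that $w_i\approx0$ for $i>j$. Then $D_xv_j\equiv E_{j+1}^{-1}v_{j+1}\approx0$. So $v_j\approx\psi_j(y)$, where $\psi_j=v_j|_{x=0}$. Now~\eqref{e:system} and~\eqref{e:J} become
$$
(\omega-Q_j)\psi_j+w_j\approx0 .
$$
Apply $\Pi_j$ and use $\Pi_j\psi_j=z_j$. The first part of~\eqref{e:hyp} gives $w_j\approx(G_j-\omega)z_j$. If $j>m$, then $z_j\approx0$, so $w_j\approx0$. The second part of~\eqref{e:hyp} then gives $\psi_j\approx0$, so $v_j\approx0$. This proves~\eqref{e:claim}.

\noindent\textbf{Step 3: invertibility.} Take $m=-1$ in~\eqref{e:claim}. Then $w\approx0$, and $u$ is $O(h^{-C}\mathsf e)$ microlocally near $\Sigma$. Proposition~\ref{l:outgoing}(2) gives $\|u\|_{H^s}+\|w\|\leq Ch^{-C}\mathsf e$. For $N_1$ large we absorb the last term of $\mathsf e$ and obtain
$$
\|u\|_{H^s}+\|w\|\leq Ch^{-C}(\|\mathsf f\|_{H^{s-1}}+\|z\|).
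$$
By Proposition~\ref{l:fredholm}, the problem~\eqref{e:grushin} has index zero. In case (S) this is true for each $k$, since $P(\omega)$ is invertible for large $\Imag\omega$. So the problem is invertible, with a holomorphic inverse of norm $O(h^{-C})$.

Let $E_{-+}$ be the map $z\mapsto w$ for $\mathsf f=0$. Properties (1) and (3) follow from the Schur complement formula and the Gohberg--Sigal theory of multiplicities~\cite[Appendix~C]{DZ}. For (2), apply~\eqref{e:claim} with $\mathsf f=0$ and $z\in\mathcal E_m$; in this case $\mathsf e=O(h^{N_1-C})\|z\|$.
\end{proof}

\appendix
\section{A static metric without a quantization condition}\label{s:example}

We prove Theorem~\ref{t:no}. Let $a=\Omega=0$ and $\Omega_0=\sqrt{1-9\Lambda M_0^2}/(3\sqrt3M_0)$. Take $\chi(r)$ supported near $3M_0$ and equal to one in a smaller neighborhood of this point. Viewing $\mathbb S^2$ as a subset of $\mathbb R^3$, put $w(y)=y_1^2-y_2^2$ and
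$$
g=g^\circ+(e^{-2\varepsilon\chi w}-1)\frac{r^2}{\Delta_r}\,dr^2 .
$$
Near $r=3M_0$ we have $p^2=r^{-4}(\Delta_r^2e^{2\varepsilon w}\xi_r^2+\Delta_r|\eta|^2)$. So the set $\{r=3M_0,\ \xi_r=0\}$ is still invariant, and by persistence it is $K$. The flow on it is periodic, with $p_K=\Omega_0|\eta|$. By Section~\ref{s:persistence}, $\Gamma$ is smooth near $K$. Thus Section~\ref{s:radial} applies, with smooth symbols and without any restriction on the angular momentum.

\smallskip\noindent\textbf{The Lyapunov exponent.} Along a great circle $y(\sigma)$, parametrized by arclength, the transversal variational equation is $\zeta''=e^{2\varepsilon w(y(\sigma))}\zeta$. The Lyapunov exponent $\beta_\varepsilon$ is a smooth function of $\varepsilon$ and of the unit normal $\mathbf n\in\mathbb S^2$ to the circle. Averaging the associated Riccati equation gives
$$
\beta_\varepsilon(\mathbf n)=\Omega_0\Big(1+\frac\varepsilon2(\mathbf n_2^2-\mathbf n_1^2)+O(\varepsilon^2)\Big)\quad\text{in }C^\infty(\mathbb S^2).
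$$
For small $\varepsilon\neq0$ this is a Morse function with saddle points. Let $\mathfrak n$ be the pushforward of the normalized area measure under $-\beta_\varepsilon/2$, and let $t_0$ be a saddle value of $-\beta_\varepsilon/2$. Then
\begin{equation}\label{e:log}
\mathfrak n([t_0-\epsilon,t_0+\epsilon])\asymp\epsilon\log(1/\epsilon)\quad\text{as }\epsilon\to0 .
\end{equation}

\smallskip\noindent\textbf{The QNMs.} By Weinstein's averaging theorem~\cite{We} and~\eqref{e:subQ}, we can conjugate $Q_m$ to an operator commuting with $\mathsf L$. On spherical harmonics of degree $l$ it has the form
$$
\Omega_0\ell-i(m+\tfrac12)T_l+O(l^{-1}).
$$
Here $T_l$ is the restriction of a selfadjoint operator with principal symbol $\beta_\varepsilon$. Its spectrum lies within $o(1)$ of the range of $\beta_\varepsilon$. Also by~\cite{We}, the normalized eigenvalue distribution of $-T_l/2$ tends to $\mathfrak n$.

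Put $\nu_0=\Omega_0$. Apply Proposition~\ref{l:radial} in
$$
\mathscr D=\{|\Real\omega-\Omega_0\ell|<\tfrac23\Omega_0,\ -\Omega_0<\Imag\omega<C_e+1\},
$$
with $\mathcal E_0$ the space of harmonics of degree $l$, and $\mathcal E_m=0$ for $m>0$. For small $\varepsilon$, all other blocks are invertible with bounded inverses, so~\eqref{e:hyp} holds. We get
$$
E_{-+}(\omega)=\Omega_0\ell-\tfrac i2T_l-\omega+O(l^{-1}).
$$
So the QNMs in $\mathscr D$ lie within $O(l^{-1})$ of the spectrum of the normal matrix $\Omega_0\ell-\frac i2T_l$. Integrate $(\omega-\Omega_0\ell)^j\tr(E_{-+}^{-1}\partial_\omega E_{-+})$ over a contour at a fixed distance from this spectrum. This shows that there are $2l+1$ QNMs in $\mathscr D$, and that their normalized moments have the same limits as those of the eigenvalues.

Summing over $l$, we find for each $\psi\in C_0(-\Omega_0,\infty)$ that the QNMs satisfy
\begin{equation}\label{e:true}
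R^{-2}\sum_{0<\Real\omega\leq R}\psi(\Imag\omega)\ \to\ \Omega_0^{-2}\int\psi\,d\mathfrak n\quad\text{as }R\to\infty .
\end{equation}

\smallskip\noindent\textbf{The contradiction.} Suppose that the QNMs agreed modulo $o(1)$ with numbers of the form~\eqref{e:F}. Counting lattice points, we see that the limit in~\eqref{e:true} would equal
$$
\sum_{m<M}\int_{-1}^1\psi(\Imag f_{m,1}(\tau))\,\frac{d\tau}{2f_{m,0}(\tau)^2}.
$$
Consider the mass which this measure gives to $[t_0-\epsilon,t_0+\epsilon]$. If $t_0$ is a critical value of one of the $C^2$ functions $\Imag f_{m,1}$ on $[-1,1]$, the mass is at least $c\sqrt\epsilon$. Otherwise it is at most $C\epsilon$. Both alternatives contradict~\eqref{e:log}. \qed

\end{document}
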